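\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

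\begin{document}

\title[Failure of almost sure well-posedness for supercritical wave systems]{Failure of almost sure regularity and uniqueness for defocusing wave systems in the whole energy-supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq3$ and every energy-supercritical power $p$, we construct a defocusing wave system on $\R^d$ with an open set of data whose solutions blow up at a single point and then admit a continuum of energy-conserving continuations. The nonlinearity differs from $|u|^{p-1}u$ by an arbitrarily small relative error, and the blowup survives small changes of the potential. Consequently, for Wiener randomized smooth data, global regularity and uniqueness both fail with positive probability. This covers all $p>5$ on $\R^3$ and the cubic power on $\R^d$, $d\geq5$. The proof stabilizes a discretely self-similar solution by auxiliary fields that act as a feedback control.
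\end{abstract}

\maketitle

\section{Introduction}

\subsection{Energy-supercritical nonlinear wave equations}

We study the defocusing nonlinear wave system
\begin{equation}\label{NLW}
\begin{cases}
\pa_t^2u-\Delta u+\nabla G(u)=0,\\
(u,\pa_tu)|_{t=0}=\phi=(\phi_0,\phi_1),
\end{cases}
\qquad u:\R\times\R^d\to\R^m,\quad d\geq3.
\end{equation}
Here $G$ is a \emph{defocusing potential of order $p$}. This means that $G\in C^\infty(\R^m)$, $G(0)=0$, $v\cdot\nabla G(v)>0$ for $v\neq0$, and $G(\lambda v)=\lambda^{p+1}G(v)$ whenever $|v|\geq1$ and $\lambda\geq1$. The model nonlinearity is $|u|^{p-1}u$. Regular solutions conserve the positive energy
\[
E(u)=\int_{\R^d}\frac12|\pa_tu|^2+\frac12|\nabla u|^2+G(u)\,dx.
\]
Where $|u|$ is large, the equation is invariant under
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda^\alpha u(\lambda t,\lambda x),\qquad\alpha:=\frac2{p-1}.
\end{equation}
It is \emph{energy-supercritical} if $p>\frac{d+2}{d-2}$, or equivalently if $2\alpha+2<d$. We assume this throughout.

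The random data theory of Bourgain \cite{Bo} and of Burq and Tzvetkov \cite{BT1,BT2} shows that an equation can be well posed for almost all data in a space where it is deterministically ill posed. Pocovnicu \cite{P} carried this theory up to the energy-critical power: she proved almost sure global existence and uniqueness below the energy space on $\R^4$ and $\R^5$. The case of $\R^3$ is due to Oh and Pocovnicu \cite{OP}, and scattering results were obtained in \cite{DLM,Br,Sp}.

The argument of \cite{P} perturbs off the deterministic global theory, which ends at the critical power. Beyond it, compactness arguments give global weak solutions almost surely \cite{BTT,La}, with no information on their regularity or uniqueness. This leaves two questions.
\begin{itemize}
\item[(Q1)] Do random smooth data almost surely give global smooth solutions?
\item[(Q2)] If singularities do form, is the finite-energy solution still almost surely unique?
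\end{itemize}
A positive answer to (Q1) would agree with a conjecture of Klainerman for the scalar equation on $\R^3$ \cite{K2}, according to which singular solutions exist but are unstable, and generic data are globally regular. We show that, for systems, both answers are negative at every supercritical pair $(d,p)$.

\subsection{Wiener randomization}

We use the randomization of \cite{P}; see also \cite{BOP,LM}. Let $\psi\in C_c^\infty(\R^d)$ be even and nonnegative, with $\sum_{n\in\Z^d}\psi(\cdot-n)=1$. Let $g_{n,j}$, $n\in\Z^d$, $j=0,1$, be standard complex Gaussian variables, real for $n=0$ and independent apart from the relations $g_{-n,j}=\overline{g_{n,j}}$. For $\phi$ in $\cH^s:=H^s(\R^d;\R^m)\times H^{s-1}(\R^d;\R^m)$, set
\begin{equation}\label{rand}
\phi^\omega=(\phi_0^\omega,\phi_1^\omega),\qquad\phi_j^\omega:=\sum_{n\in\Z^d}g_{n,j}(\omega)\,\psi(D-n)\phi_j.
\end{equation}

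\subsection{Main results}

\begin{theorem}[Stable blowup and non-uniqueness]\label{main}
Let $d\geq3$, $p>\frac{d+2}{d-2}$, and $\eps>0$. There exist integers $m$ and $s>\frac d2+1$, a defocusing potential $G$ of order $p$ on $\R^m$ satisfying
\begin{equation}\label{close}
\big|\nabla G(v)-|v|^{p-1}v\big|\leq\eps|v|^p\qquad\text{for }|v|\geq1,
\end{equation}
and an open ball $\cU\subset\cH^s$, centered at a smooth compactly supported pair $\phi_*$, such that the following holds for every $\phi\in\cU$.

\smallskip\noindent
{\rm(i)} The $\cH^s$ solution $u$ of \eqref{NLW} has a finite maximal time $T$. There is a point $X_*=(T,x_*)$ such that $|u(X)|\sim|X-X_*|^{-\alpha}$ for $X=(t,x)$ near $X_*$, and $u$ is bounded outside every neighborhood of $X_*$.

\smallskip\noindent
{\rm(ii)} There exist $T'>T$ and a one-parameter family of distinct solutions $u^a$ of \eqref{NLW} on $[0,T']$, all equal to $u$ on $[0,T)$, with
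\begin{equation}\label{class}
(u^a,\pa_tu^a)\in C([0,T'];\cH^1),\qquad u^a\in L^p_t([0,T'];L^{2p}_x).
\end{equation}
Each $u^a$ conserves the energy and is bounded outside every neighborhood of $X_*$.
\end{theorem}

The class \eqref{class} is the analogue of the Strichartz class used for uniqueness at the critical power in \cite{P}. The next result shows that the blowup requires no fine tuning of $G$.

\begin{theorem}[Stability with respect to the potential]\label{robust}
In Theorem \ref{main}, there exist $\eps'>0$ and a ball $B\subset\R^d$ with the following property. Let $G'$ be a defocusing potential of order $p$ on $\R^m$, and let $\phi\in\cH^s$. If
\[
\|G'-G\|_{C^{s+2}(\{|v|\leq2\})}<\eps'\qquad\text{and}\qquad\|\phi-\phi_*\|_{\cH^s(B)}<\eps',
\]
then the solution of \eqref{NLW} with potential $G'$ blows up in finite time.
\end{theorem}

\begin{theorem}[Failure of almost sure global well-posedness]\label{random}
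Let $G$ and $\cU$ be as in Theorem \ref{main}.

\smallskip\noindent
{\rm(i)} For every $\phi\in\cU$, both conclusions of Theorem \ref{main} hold for $\phi^\omega$ with positive probability.

\smallskip\noindent
{\rm(ii)} For every $\theta<1$, there is a Schwartz pair $\phi$ such that the solution with data $\phi^\omega$ blows up in finite time with probability greater than $\theta$.
\end{theorem}

The theorem of \cite{P} applies to the randomization of every pair in the relevant Sobolev space, including the smooth ones. Theorem \ref{random} therefore excludes a supercritical analogue for defocusing systems at any regularity. The range of $p$ is optimal on $\R^3$, where all defocusing systems with $p\leq5$ are globally regular; see the discussion and references in \cite[Section 1]{T}.

\begin{remark}
The potential is constructed, and $m$ is large and depends on $\eps$. We prove nothing about the scalar equation or about the exact nonlinearity $|u|^{p-1}u$. Also, the Hessian of $G$ need not be close to that of the model. What \eqref{close} shows is that a positive answer to (Q1) or (Q2) for the model cannot come from an argument that tolerates a small relative error in the nonlinearity, uniformly in $m$.
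\end{remark}

We now describe the proof. As in the work of Tao \cite{T}, we choose a discretely self-similar solution first and the potential afterwards. The solution determines the Hessian of $G$ along its image only in the tangential directions. The rest of the Hessian is free, and we treat it as a control.

The linearized equation has finitely many slowly decaying or growing modes. Apart from those generated by symmetries, each can be detected and removed through the normal directions. This reduces to the fact that a purely tangential mode comes from a Killing field and a dilation. The resulting feedback is nonlocal and irreversible, but it can be imitated by a local Hamiltonian coupling to auxiliary fields. Such a field is struck once to record a measurement and once more to act on it, and is then left to disperse. One further field has a growing mode in the forward light cone, which produces the non-uniqueness.

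\subsection{Blowup and non-uniqueness results regarding NLW}

The closest earlier result is Tao's \cite{T}. For $d=3$ and $p>5$, he found a defocusing system with a smooth solution that blows up. We take from his paper the idea of prescribing the Gram matrix of the solution and applying Nash's embedding theorem. His solution is constructed in the backward light cone, and its stability is not addressed.

For pure powers, blowup is known for complex-valued solutions when $d\geq4$ and $p$ is suitable \cite{SWZ1,BC}. It has recently been proved for real-valued solutions by Cadiot, Ionescu, and Palasek \cite{CIP} for certain pairs with $d\geq6$, and by Shao, Wei, and Zhang \cite{SWZ2} for $d\geq4$ and large odd $p$. These theorems do not provide an open set of blowup data, so they do not decide (Q1).

For the defocusing Schr\"odinger equation, blowup of finite codimension was discovered in \cite{MRRS}. The preprint \cite{OAI} obtains an open set of blowup data on $\mathbb T^{12}$ for certain large powers, and deduces blowup with positive probability. We make the same deduction, but our route to stability is different. Concerning (Q2), Qu and Zhang \cite{QZ} construct nontrivial singular weak solutions of semilinear wave equations with zero data. Such solutions cannot conserve a positive energy.

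Several other ideas are borrowed. The oscillating components in Section \ref{sec:profile} are Nash twists \cite{N1}. Stabilization through the unstable spectral subspace is classical in control theory \cite{Tr}, and our impulsive coupling resembles von Neumann's model of measurement. The passage from linear to nonlinear stability follows the scheme of Donninger \cite{D}. Non-uniqueness from an unstable forward self-similar solution is the mechanism of Jia and \v{S}ver\'ak \cite{JS}; see also \cite{ABC}. We implement it with Klainerman's vector fields \cite{K1}.

\subsection{Notations}

We write $X=(t,x)$, denote its Euclidean norm by $|X|$, and set $\R^{1+d}_*=\R^{1+d}\setminus\{0\}$. Greek indices are raised, and traces are taken, with $\eta=\operatorname{diag}(-1,1,\dots,1)$. Thus $\Box=-\pa_t^2+\Delta$, and \eqref{NLW} reads $\Box u=\nabla G(u)$. We write $\pa=(\pa_t,\nabla)$, let $B_r$ be the ball $\{|x|<r\}$, and identify $\mathbb C$ with $\R^2$. Note that $\alpha p=\alpha+2$.

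For $\Lambda>1$, a function $f$ on $\R^{1+d}_*$ is \emph{$\Lambda$-homogeneous of degree $a$} if $f(\Lambda X)=\Lambda^af(X)$. The quotient of $\R^{1+d}_*$ by the dilation $\Lambda$ is a compact manifold, denoted by $Q_\Lambda$.

Section \ref{sec:profile} constructs self-similar solutions and their potentials. Sections \ref{sec:linear} and \ref{sec:control} study and stabilize the linearized flow. Section \ref{sec:blowup} proves Theorem \ref{main} (i) and Theorem \ref{robust}, Section \ref{sec:forward} proves Theorem \ref{main} (ii), and Section \ref{sec:random} proves Theorem \ref{random}.

\section{Self-similar profiles and their potentials}\label{sec:profile}

\begin{definition}
An \emph{$\eps$-profile with ratio $\Lambda$} is a smooth map $U:\R^{1+d}_*\to\R^m\setminus\{0\}$, $\Lambda$-homogeneous of degree $-\alpha$, with the following properties.

\noindent(a) The map $U/|U|$ embeds $Q_\Lambda$ in the unit sphere, and $d+1$ of its components form the vector $rX/|X|$ for a constant $r>0$.

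\noindent(b) The function $g:=\frac1{p+1}U\cdot\Box U$ satisfies $\pa_\mu g=\pa_\mu U\cdot\Box U$.

\noindent(c) For some smooth $\psi_0$ with $\|\psi_0\|_{C^1(\R^{d+1})}<\eps$,
\[
(p+1)g=\big(1+\psi_0(rX/|X|)\big)|U|^{p+1},\qquad\big|\Box U-|U|^{p-1}U\big|<\eps|U|^p.
\]
\end{definition}

The function $g$ and condition (b) depend only on $N=|U|^2$ and $h_{\mu\nu}=\pa_\mu U\cdot\pa_\nu U$, because
\begin{equation}\label{gram}
U\cdot\Box U=\tfrac12\Box N-\tr h,\qquad\pa_\nu U\cdot\Box U=\pa^\mu h_{\mu\nu}-\tfrac12\pa_\nu\tr h.
\end{equation}

\begin{proposition}\label{prop:profile}
For every $\eps>0$ there is an $\eps$-profile $U$ with ratio $e$ such that the vectors $U$, $\pa_\mu U$, $\pa_\mu\pa_\nu U$ $(\mu\leq\nu)$ are linearly independent at every point. Its first two components are $r|U|e^{i\vartheta}$, where $\vartheta=2\pi\log|X|$.
\end{proposition}

\begin{proof}
{\bf Step 1} (A conserved tensor).
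For small $\epsilon>0$, let $f\geq0$ be a smooth radial function supported in the shell $\{1<|y|<1+\epsilon\}\subset\R^d$, with $\int f=1$ and $f\lesssim\epsilon^{-1}$. With $\mathsf k=(1,y)$, define
\[
T^{\mu\nu}(t,x)=\int_{\R^d}\mathsf k^\mu\mathsf k^\nu\,|x-ty|^{-2\alpha-2}f(y)\,dy.
\]
The kernel is locally integrable, since $2\alpha+2<d$. For $t\neq0$ the integral is a convolution with a test function, evaluated at $x/t$. Near $t=0$, $x\neq0$, the integrand is smooth. Hence $T$ is smooth on $\R^{1+d}_*$ and homogeneous of degree $-2\alpha-2$. Since $\pa_t+y\cdot\nabla$ annihilates the kernel, $\pa_\mu T^{\mu\nu}=0$.

Let $|X|=1$. The kernel is bounded below, so $T^{\mu\nu}\xi_\mu\xi_\nu\gtrsim\int(\mathsf k\cdot\xi)^2f\gtrsim|\xi|^2$ uniformly in $\epsilon$. On the other hand,
\[
0<\tr T=\int(|y|^2-1)|x-ty|^{-2\alpha-2}f\,dy\lesssim\int_{1<|y|<1+\epsilon}|x-ty|^{-2\alpha-2}dy\lesssim\epsilon^{1-\frac{2\alpha+2}d}.
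\]
For the last bound, use that the shell has measure $O(\epsilon)$, and that the integrand is bounded if $|t|\leq\frac14$. Let $c_p=\frac12((d-1)p-d-3)>0$. We fix $\epsilon$ so small that, with
\[
g_0:=c_p^{-1}\tr T>0,\qquad h_0:=T-\tfrac{p-1}2g_0\,\eta,
\]
the tensor $h_0$ is positive definite. Note that $\tr h_0=-(p+1)g_0$.

\medskip\noindent
{\bf Step 2} (The Gram matrix).
Let $N_0=((p+1)g_0)^{2/(p+1)}$, which has degree $-2\alpha$. For large $\lambda$, set
\[
N=\lambda^{2\alpha}N_0,\qquad g=\lambda^{2\alpha+2}g_0+\frac{d-1}{4c_p}\Box N,\qquad h=\lambda^{2\alpha+2}T-\Big(\frac{p-1}2g-\frac14\Box N\Big)\eta.
\]
Then
\[
\tr h=\tfrac12\Box N-(p+1)g,\qquad\pa^\mu h_{\mu\nu}-\tfrac12\pa_\nu\tr h=\pa_\nu g.
\]
By \eqref{gram}, any $U$ with these $N$ and $h$ satisfies (b) with this $g$. We seek $U=N^{1/2}\Theta$, where $\Theta$ maps $Q_e$ to the unit sphere. The requirement is that $\Theta$ induce the metric
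\[
\fg:=\frac hN-\frac{dN\otimes dN}{4N^2}=\lambda^2\fg_0+\fg_1.
\]
Here $\fg_0=h_0/N_0>0$, and $\fg_1$ is independent of $\lambda$. With $V:=N_0^{(p-1)/2}$, we have $\tr\fg_0=-V$ and $N^{(p-1)/2}=\lambda^2V$.

\medskip\noindent
{\bf Step 3} (The embedding).
Let $\delta>0$ be small. At a given point, write $\fg_0=\sum_\mu e_\mu\otimes e_\mu$ with $\eta$-orthogonal covectors $e_\mu$. The $2^d$ covectors $\xi=e_0\pm e_1\pm\dots\pm e_d$ satisfy $\xi^\mu\xi_\mu=-V$, and the average of $\xi\otimes\xi$ is $\fg_0$. Taking locally linear phases and a fine partition of unity, we obtain finitely many $a_l,\varphi_l\in C^\infty(Q_e;\R)$ such that $\sum a_l^2=1$,
\[
|\pa^\mu\varphi_l\pa_\mu\varphi_l+V|\leq\delta V\ \text{ on }\supp a_l,\qquad(1-\delta^2)\fg_0\leq\sum a_l^2\,d\varphi_l^2\leq(1+\delta^2)\fg_0.
\]
Then $\fh:=\delta^{-1}\big(\fg_0-(1-\delta)\sum a_l^2d\varphi_l^2\big)$ lies between $\frac12\fg_0$ and $2\fg_0$.

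Let $\iota=(e^{i\vartheta},X/|X|)$, an embedding of $Q_e$ with $|\iota|^2=2$. With $6r^2=\delta/2$, put
\[
\Theta_1=r(\iota,\iota\otimes\iota),\qquad\Theta_2=\sqrt{1-\delta}\,\big(a_le^{i\lambda\varphi_l}\big)_l.
\]
Subtracting from $\fg$ the metrics induced by $\Theta_1$ and $\Theta_2$ leaves $\delta\lambda^2\fh+\mathfrak r$, with $\mathfrak r$ independent of $\lambda$. Choose $C_0$ such that $\mathfrak r+C_0\fh>0$. By Nash's theorem \cite{N2}, $\fh$ and $\mathfrak r+C_0\fh$ are induced by smooth maps $\Psi'$ and $\Psi''$ into a Euclidean space whose dimension depends only on $d$. Set
\[
\Psi=\big((\delta\lambda^2-C_0)^{1/2}\Psi',\Psi''\big)\in\R^q,\qquad\Theta_3=\rho\,\big(e^{i\Psi_l/\rho}\big)_{l\leq q},\qquad q\rho^2=\delta/2.
\]
Then $\Theta=(\Theta_1,\Theta_2,\Theta_3)$ has norm one, induces $\fg$, and satisfies (a).

The components of $\Theta_1$ span the polynomials of degree at most two in $\iota$. They therefore realize every $2$-jet at every point, and so do their products with $N^{1/2}$. This is the required linear independence.

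It remains to check (c). On $\{1\leq|X|\leq e\}$,
\[
\Box\Theta_2=\lambda^2V\Theta_2+O(\delta\lambda^2)+O_\delta(\lambda),\qquad|\Box\Theta_3|\lesssim\rho^{-1}|\pa\Psi|^2+|\Box\Psi|\leq C\sqrt\delta\lambda^2+O_\delta(\lambda).
\]
Also $|\Theta_1|+|\Theta_3|\lesssim\sqrt\delta$, $\Box\Theta_1=O(1)$, and $\pa\Theta=O_\delta(\lambda)$. Hence
\[
|U|^{-p}\big|\Box U-|U|^{p-1}U\big|\leq C\sqrt\delta+O_\delta(\lambda^{-1}).
\]
Finally, $(p+1)gN^{-(p+1)/2}-1$ is $\lambda^{-2}$ times a fixed smooth function of $X/|X|$. So (c) holds if we take first $\delta$ small and then $\lambda$ large.
\end{proof}

Let $\Pi(X)$ be the orthogonal projection onto the orthogonal complement of $U,\pa_0U,\dots,\pa_dU$. These $d+2$ vectors are independent by (a). Vectors in the range of $\Pi$ are called \emph{normal}. A smooth symmetric matrix field $H$, $\Lambda$-homogeneous of degree $-2$, is \emph{compatible} with $U$ if
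\begin{equation}\label{compat}
HU=p\,\Box U,\qquad H\pa_\mu U=\pa_\mu\Box U.
\end{equation}

There is a formula for such fields. Let $Y=(U,\pa U)$ and $Y'=(p\Box U,\pa\Box U)$ be $m\times(d+2)$ matrices, and let $\Xi=Y'(Y^TY)^{-1}Y^T$. Differentiating the two identities in (b) shows that $Y^TY'$ is symmetric. It follows that, for any symmetric $\widetilde H$ that is $\Lambda$-homogeneous of degree $-2$, the field
\begin{equation}\label{Hformula}
H[U,\widetilde H]:=\Pi\widetilde H\Pi+\Pi\,\Xi+\Xi^T
\end{equation}
is symmetric and maps $Y$ to $Y'$. Thus it is compatible with $U$. If $\widetilde H$ is itself compatible, then $\Xi=\widetilde H(1-\Pi)$, and so $H[U,\widetilde H]=\widetilde H$.

\begin{lemma}\label{lem:potential}
Let $U$ be an $\eps$-profile, and let $H$ be compatible with $U$. There is $G_h\in C^\infty(\R^m\setminus\{0\})$, homogeneous of degree $p+1$, such that
\[
\nabla G_h(U)=\Box U,\qquad\nabla^2G_h(U)=H,\qquad\big|\nabla G_h(v)-|v|^{p-1}v\big|\leq C\eps|v|^p,
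\]
where $C$ depends only on $p$.
\end{lemma}

\begin{proof}
By (a), the cone $\Gamma=\{\lambda U(X):\lambda>0\}$ is an embedded submanifold. At $y=\lambda U(X)$, set $\tilde g=\lambda^{p+1}g$, $\tilde f=\lambda^p\Box U$, and $\tilde H=\lambda^{p-1}H$. These are well defined by homogeneity. Conditions (b) and \eqref{compat} say that $d\tilde g=\tilde f\cdot dy$ and $d\tilde f=\tilde H\,dy$ on $\Gamma$.

In a conic tubular neighborhood, write $v=y+n$ with $n\perp T_y\Gamma$, and define
\[
G_1(v)=\tilde g(y)+\tilde f(y)\cdot n+\tfrac12n\cdot\tilde H(y)n.
\]
Then $dG_1=(\tilde f+\tilde Hn)\cdot(dy+dn)+O(|n|^2)$. Hence $\nabla G_1=\tilde f$ and $\nabla^2G_1=\tilde H$ on $\Gamma$.

Let $G_0(v)=\frac1{p+1}(1+\psi_0(v'/|v|))|v|^{p+1}$, where $v'$ consists of the $d+1$ components singled out in (a). By (c), $\nabla G_0=|v|^{p-1}v+O(\eps|v|^p)$. On $\Gamma$, we have $G_1=G_0$ and $\nabla(G_1-G_0)=O(\eps|y|^p)$. Take
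\[
G_h=G_0+\chi\Big(\frac{|n|}{\delta|y|}\Big)(G_1-G_0),
\]
with a cutoff $\chi$ equal to one near zero. The gradient of the last term is at most $(C\eps+C'\delta)|v|^p$, with $C'$ independent of $\delta$. It suffices to take $\delta$ small.
\end{proof}

\section{Linear estimates in the backward cone}\label{sec:linear}

Let $H$ be a smooth matrix field, $\Lambda$-homogeneous of degree $-2$. We consider
\begin{equation}\label{lin}
\Box w=Hw\qquad\text{in}\quad K:=\{t<0,\ |x|\leq2|t|\}.
\end{equation}
Fix an integer $k>\frac d2+1$, and set $\cH=\cH^k(B_2)$ and $\kappa=k-\frac d2+\alpha$. The \emph{state} of $w$ at scale $\tau>0$ is
\[
W(\tau)=\big(\tau^\alpha w(-\tau,\tau\,\cdot),\ \tau^{\alpha+1}(\pa_tw)(-\tau,\tau\,\cdot)\big)\in\cH.
\]
By finite speed of propagation, $W(1)$ determines $W(\tau)$ for $\tau\leq1$. Let $M$ be the bounded operator $W(1)\mapsto W(\Lambda^{-1})$. Then $M^nW(1)=W(\Lambda^{-n})$.

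\begin{lemma}\label{lem:linear}
{\rm(i)} If $H=0$, then $\|W(\tau)\|\lesssim\tau^\alpha\|W(1)\|$ for $\tau\leq1$.

\noindent{\rm(ii)} The essential spectral radius of $M$ is at most $\Lambda^{-\kappa}$.

\noindent{\rm(iii)} If $w$ vanishes in $\{|x|<|t|,\ -1<t<0\}$, then $\|W(\tau)\|\lesssim\tau^\kappa\|W(1)\|$ for $\tau\leq1$.
\end{lemma}

\begin{proof}
Extend the data to $\R^d$. A free wave stays bounded in $\cH^k$ for $-1\leq t\leq0$. So the top-order derivatives of $W(\tau)$ are $O(\tau^\kappa)$ in $L^2$, and $W(\tau)$ is $O(\tau^\alpha)$ in $L^\infty$. This proves (i).

By Poincar\'e's inequality, the free map $W(1)\mapsto W(\tau)$ is within $O(\tau^\kappa)$ of an operator with values in a fixed finite-dimensional space of polynomials. For fixed $\tau$, the Duhamel term generated by $Hw$ is bounded from $\cH$ to $\cH^{k+1}(B_2)$, and hence is compact. The essential norm of $M^n$ is therefore $O(\Lambda^{-\kappa n})$, which gives (ii).

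For (iii), fix $\tau$. For $-1\leq t\leq-\tau$, let $\mathsf e(t)$ be the norm of $\pa\nabla^{k-1}w(t)$ in $L^2(|x|\leq|t|+\tau)$. In this ball, $w(t)$ is supported in a shell of width $\tau\leq|t|$. Hence $\|\nabla^jw\|_{L^2}\lesssim\tau^{k-j}\mathsf e(t)$ for $j\leq k$. Since $|\nabla^iH|\lesssim|t|^{-2-i}$,
\[
\|\nabla^{k-1}(Hw)\|_{L^2}\lesssim\tau|t|^{-2}\mathsf e(t).
\]
The integral of $\tau|t|^{-2}$ over $[-1,-\tau]$ is at most one. The local energy inequality and Gronwall's lemma give $\mathsf e(-\tau)\lesssim\mathsf e(-1)$. Rescaling and using Poincar\'e's inequality again, we obtain (iii).
\end{proof}

Now let $H$ be compatible with a profile $U$. For any functions or distributions $\xi^\mu$ and $\zeta$, \eqref{compat} gives
\begin{equation}\label{tangent}
\begin{split}
(\Box-H)(\xi^\mu\pa_\mu U+\zeta U)={}&\big(2\pa^\nu\xi^\mu-(p-1)\zeta\eta^{\mu\nu}\big)\pa_\mu\pa_\nu U\\
&+(\Box\xi^\mu+2\pa^\mu\zeta)\pa_\mu U+(\Box\zeta)U.
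\end{split}
\end{equation}
This vanishes if $\zeta=\alpha c$ and $\xi-cX$ is a Killing field of $\eta$, with $c$ constant. We call these solutions \emph{symmetry modes}. They arise from translations, Lorentz transformations, and \eqref{scaling}. Since $\xi$ is affine, a symmetry mode that vanishes on an open set has $\xi=0$ and $\zeta=0$. Let $\cS\subset\cH$ be the space of their states at scale one. It is invariant under $M$, which acts on it with eigenvalues $\Lambda$ and $1$.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $U$ be as in Proposition \ref{prop:profile}. If a distribution $w$ on a connected open subset of $\R^{1+d}_*$ satisfies $\Box w=Hw$ and $\Pi w=0$, then it is a symmetry mode.
\end{lemma}

\begin{proof}
Write $w=\xi^\mu\pa_\mu U+\alpha c\,U$, with distributions $\xi^\mu$ and $c$. By \eqref{tangent} and linear independence,
\[
\pa^\mu\xi^\nu+\pa^\nu\xi^\mu=2c\,\eta^{\mu\nu},\qquad\Box\xi^\mu=-2\alpha\,\pa^\mu c.
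\]
The trace and the divergence of the first equation give $\Box\xi^\mu=-(d-1)\pa^\mu c$. Since $2\alpha<d-1$, $c$ is constant. Then $\xi-cX$ solves Killing's equation.
\end{proof}

\section{Stabilization by auxiliary fields}\label{sec:control}

The following proposition is the core of the paper. We set $b_*=\frac{3d-1}2$.

\begin{proposition}\label{prop:stable}
For every $\eps>0$, there exist an $\eps$-profile $U_*$ with some ratio $\Lambda$, a compatible field $H$, and an integer $k\geq3d+3$ with the following properties.

\noindent{\rm(i)} The operator induced by $M$ on $\cH/\cS$ has spectral radius less than one.

\noindent{\rm(ii)} There is a constant unit vector $\mathbf e$ such that $H\mathbf e=-b_*(b_*+1)t^{-2}\mathbf e$ for $|x|\leq t$.
\end{proposition}

\begin{proof}
Let $U$, with values in $\R^{m_0}$, be given by Proposition \ref{prop:profile}, and let $H_0=H[U,0]$. In Steps 1--5, the symbols $M$, $\cH$, $\cS$, and $\Pi$ refer to this pair, with ratio $e$.

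\medskip\noindent
{\bf Step 1} (Spectral splitting).
Let $R>e$ exceed the spectral radius of $M$ for $k=3d+3$. An eigenvalue for a larger $k$ is also an eigenvalue for $k=3d+3$. By Lemma \ref{lem:linear} (ii), $R$ thus exceeds the spectral radius for every $k\geq3d+3$. Fix such a $k$ with $e^{-\kappa}<R^{-1}$. Choose $\varrho\in(e^{-\kappa},R^{-1})$ such that the circle of radius $\varrho$ misses the spectrum.

Let $P$ be the spectral projection for the exterior of this circle, and let $\mathcal E$ be its range. Then $\mathcal E$ is finite dimensional, it contains $\cS$, and
\begin{equation}\label{split}
\|M^n\|\lesssim R^n,\qquad\|M^n(1-P)\|\lesssim\varrho^n,\qquad\|M^nW\|\gtrsim\varrho^n\|W\|\quad(W\in\mathcal E).
\end{equation}

\medskip\noindent
{\bf Step 2} (Observability).
A \emph{measurement} is a functional
\[
W(1)\mapsto\int b(x)\cdot w(t,x)\,dx,
\]
where $-1<t<0$, $b\in C_c^\infty(B_{|t|})$, and $b(x)$ is normal at $(t,x)$. Measurements vanish on $\cS$.

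Conversely, suppose that all measurements vanish on $W\in\mathcal E$. Then $\Pi w=0$ in the open light cone. By Lemma \ref{lem:rigid}, there is $\sigma\in\cS$ such that the solution with state $W-\sigma\in\mathcal E$ vanishes there. Lemma \ref{lem:linear} (iii) and the last bound in \eqref{split} force $W=\sigma$.

We can therefore fix finitely many measurements whose common kernel in $\mathcal E$ is $\cS$. Their supports are compact subsets of the open light cone. Hence there is $\tau_1>0$ such that $\{-\tau_1\leq t\leq0,\ |x|\leq3\tau_1\}$ lies in the timelike future of every point of these supports.

\medskip\noindent
{\bf Step 3} (Controllability).
Let $\Sigma=(-\tau_1,0)\times\R^d$. For $f\in C_c^\infty(\Sigma;\R^{m_0})$, let $w$ be the forward solution of $(\Box-H_0)w=f$. Define its \emph{effect} by
\[
\cK f=(M|_{\mathcal E})^{-n}PW(e^{-n})\in\mathcal E,
\]
which is independent of $n$ for large $n$. The map $\cK$ is onto. Indeed, if $w$ is a smooth solution with compactly supported data, and $\chi(t)$ passes from $0$ to $1$ inside $(-\tau_1,0)$, then $\cK(\Box-H_0)(\chi w)=PW(1)$. Such states $W(1)$ are dense in $\cH$.

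We claim that $\cK$ is still onto when restricted to normal $f$. Suppose that $\ell\in\mathcal E^*$ annihilates this restricted range. Then $\ell\circ\cK$ is a vector-valued distribution on $\Sigma$ whose normal part is zero. It vanishes on $(\Box-H_0)C_c^\infty(\Sigma)$, so it solves $\Box w=H_0w$, because $H_0$ is symmetric. By Lemma \ref{lem:rigid}, it is a symmetry mode. By finite speed of propagation, it vanishes outside $K$. Hence it is zero, and $\ell=0$.

A \emph{kick} adds a normal field $a\in C_c^\infty(\R^d;\R^{m_0})$ to $\pa_tw$ at a time $t'\in(-\tau_1,0)$. By Duhamel's formula, the effect of a normal forcing is an integral of effects of kicks. So the effects of finitely many kicks span $\mathcal E$.

\medskip\noindent
{\bf Step 4} (An ideal feedback).
Write $\mathcal E=\cS\oplus\mathcal E'$. By Steps 2 and 3, there is a combination of kicks, with coefficients linear in the measurements, whose effect is $-W$ for every $W\in\mathcal E'$. It is a finite sum of rules of the form
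\begin{equation}\label{rule}
\text{at time $t'$, add }\ a(x')\int b(x)\cdot w(t,x)\,dx\ \text{ to }\pa_tw(t',x').
\end{equation}
All measurements precede all kicks. Let $j$ be an integer such that all kicks occur before time $-e^{-j}$, and let $C:W(1)\mapsto W(e^{-j})$ be the evolution with this feedback. Then $C=M^j$ on $\cS$, and $PC=0$ on $\mathcal E'$. Thus $PCP=0$ on $\cH/\cS$.

Set $A=M^nC$. On $\cH/\cS$, each nonzero term of $M^nCM^n$ contains a factor $M^n(1-P)$. By \eqref{split},
\[
\|A^2\|_{\cH/\cS\to\cH/\cS}\lesssim(R\varrho)^n.
\]
Since $R\varrho<1$, we may fix $n$ so that $A$ has spectral radius less than one on $\cH/\cS$. This property persists under small perturbations in operator norm that leave $\cS$ invariant. Let $L=j+n$. We call the interval $[-1,-e^{-L}]$ a \emph{cycle}.

\medskip\noindent
{\bf Step 5} (A Hamiltonian realization of one cycle).
Let $D(t,x)$ be the kernel of $\sin(t\sqrt{\mathsf m^2-\Delta})/\sqrt{\mathsf m^2-\Delta}$. Inside the forward cone, it is given by the classical formula
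\[
D=c_d\,(\mathsf m/\sigma)^{\frac{d-1}2}J_{-\frac{d-1}2}(\mathsf m\sigma),\qquad\sigma=\sqrt{t^2-|x|^2},\quad c_d\neq0.
\]
Fix $\mathsf m>0$ so small that this does not vanish for $0<\sigma\leq1$.

In \eqref{rule}, only $|x'|\leq2|t'|$ and $x\in\supp b$ matter. By the choice of $\tau_1$, the function $1/D(t'-t,x'-x)$ is smooth near this compact set. Approximate it in $C^k$ by a polynomial in $(x',x)$, and absorb the monomials into $a$ and $b$. After an arbitrarily small change of $A$, the feedback is a sum of $q$ rules
\begin{equation}\label{rule2}
\text{at time $t_l'$, add }\ a_l(x')\int D(t_l'-t_l,x'-x)\,b_l(x)\cdot w(t_l,x)\,dx\ \text{ to }\pa_tw,
\end{equation}
where $a_l$ and $b_l$ are still normal.

Introduce scalar fields $z_1,\dots,z_q$ and the symmetric system
\begin{equation}\label{aux}
\Box w=H_0w+\sum_l\beta_lz_l,\qquad\Box z_l=\beta_l\cdot w+cz_l.
\end{equation}
Here $c$ is smooth, is compactly supported in $\{-1<t<-e^{-L}\}$, and equals $\mathsf m^2$ in $K$ from the first measurement to the last kick. With a mollifier $\rho_\delta$ in time, we take
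\[
\beta_l(t,x)=\Pi(t,x)\big(\rho_\delta(t-t_l)b_l(x)+\rho_\delta(t-t_l')a_l(x)\big).
\]

We claim that, as $\delta\to0$, the evolution over the cycle converges in operator norm to the evolution in which each bump $\rho_\delta$ is replaced by the corresponding jump of the velocities. Work on $\R^d$, and let $\mathsf U(t)$ be the propagator for $\beta=0$. Near one of the times $t_*\in\{t_l,t_l'\}$, the coupling has the form $\rho_\delta(t-t_*)\mathsf B(t)$. The operator $\mathsf B(t)$ multiplies the positions by a smooth matrix and places the result in the velocities. Thus $\mathsf B(t)^2=0$, and $\mathsf B(t)$ maps $\cH^k$ to $\cH^{k+1}$ and $\cH^{k-1}$ to $\cH^k$. Since $\mathsf U(t)^{\pm1}$ is Lipschitz in $t$ as a map $\cH^{i+1}\to\cH^i$, the operator
\[
\widetilde{\mathsf B}(t)=\mathsf U(t)^{-1}\mathsf B(t)\mathsf U(t)
\]
is norm continuous on $\cH^k$. The Dyson series across the bump therefore converges in norm to $\exp\widetilde{\mathsf B}(t_*)=1+\widetilde{\mathsf B}(t_*)$. This proves the claim.

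In the limiting evolution, suppose that $z$ has zero data. At time $t_l$, the velocity $\pa_tz_l$ jumps by $-b_l\cdot w$, while $w$ is unaffected because $z_l(t_l)=0$. At time $t_l'$, the velocity $\pa_tw$ jumps by $-a_lz_l(t_l')$. This is exactly \eqref{rule2}.

Fix $\delta$ small, and write the map of \eqref{aux} over one cycle as
\[
(W,Z)\mapsto(A_1W+A_2Z,\ A_3W+A_4Z).
\]
Since $\beta_l$ is normal, $(w,0)$ solves \eqref{aux} for every symmetry mode $w$. Hence $A_1\cS=\cS$ and $A_3\cS=0$. Moreover, $A_1$ is close to $A$, so it has spectral radius less than one on $\cH/\cS$.

\medskip\noindent
{\bf Step 6} (Reusing the auxiliary fields).
We have no smallness for $A_2$, $A_3$, or $A_4$. We compensate by using $N$ copies $z^1,\dots,z^N$ of the auxiliary fields in rotation. For each $i\in\Z$, the coefficients $e^{2iL}\beta(e^{iL}X)$ and $e^{2iL}c(e^{iL}X)$ are applied as in \eqref{aux} to the copy with index $i+1$ modulo $N$. The other copies evolve freely during that cycle. The resulting matrix field is smooth on $\R^{1+d}_*$ and is $\Lambda$-homogeneous of degree $-2$, with $\Lambda=e^{NL}$.

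Let $F$ be the free evolution over one cycle. If we relabel the copies after each cycle, the map over $N$ cycles is the $N$th power of
\[
(W,Z^1,\dots,Z^N)\mapsto(A_1W+A_2Z^1,\ FZ^2,\dots,FZ^N,\ A_3W+A_4Z^1).
\]
We regard $W$ as an element of $\cH/\cS$. By Lemma \ref{lem:linear} (i), there are equivalent norms, independent of $N$, in which $\|A_1\|,\|F\|\leq\rho<1$. Fix $\rho'\in(\rho,1)$, and use the norm
\[
\|W\|+\sum_{i=1}^N\omega_i\|Z^i\|,\qquad\omega_i=\frac{\|A_2\|+1}{\rho'}\Big(\frac\rho{\rho'}\Big)^{i-1}.
\]
Choose $N$ so large that $\omega_N\|A_3\|\leq\rho'-\rho$ and $\omega_N\|A_4\|\leq1$. Then the map above has norm at most $\rho'$.

We append five more scalar fields, coupled to nothing. Four have potential zero. The fifth, in a direction $\mathbf e$, has potential $-b_*(b_*+1)t^{-2}\chi(|x|/t)$ for $t>0$ and zero for $t\leq0$, where $\chi\in C_c^\infty(\R)$ equals one on $[0,1]$. All five are free waves in $K$, so their states decay. Call the complete matrix field $H^0$. It satisfies \eqref{compat} for $U^0:=(U,0)$, and both (i) and (ii) hold for the pair $(U^0,H^0)$.

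\medskip\noindent
{\bf Step 7} (A clock).
The map $U^0/|U^0|$ does not embed $Q_\Lambda$, so $H^0$ is not yet a function of the solution. We correct this with the four spare components. For small $\theta>0$, define positive $c_1$ and $c_2$ by
\[
3c_2^2=\big(1-(NL)^{-2}\big)\theta^2,\qquad c_1^2+c_2^2+\theta^2=1.
\]
Obtain $U^\theta$ from $U^0$ by replacing $r|U|(e^{i\vartheta},0,0)$ with
\[
r|U|\big(c_1e^{i\vartheta},\ c_2e^{2i\vartheta},\ \theta e^{i\vartheta/(NL)}\big).
\]
Since $c_1^2+4c_2^2+\theta^2(NL)^{-2}=1$, neither $|U|^2$ nor $\pa_\mu U\cdot\pa_\nu U$ changes. By \eqref{gram}, $g$ and (b) are preserved. The last component determines $\log|X|$ modulo $NL$, so (a) holds with ratio $\Lambda$. Finally, $U^\theta\to U^0$ in $C^\infty_{\rm loc}(\R^{1+d}_*)$ as $\theta\to0$, so (c) holds for small $\theta$.

Let $H^\theta=H[U^\theta,H^0]$. By \eqref{Hformula}, $H^\theta\to H^0$ in $C^\infty_{\rm loc}$. Also $H^\theta\mathbf e=H^0\mathbf e$, because $U^\theta\cdot\mathbf e=0$. The corresponding operators $M_\theta$ converge in norm, and the invariant spaces $\cS_\theta$ have convergent bases and constant dimension. Hence the norm of any fixed power of $M_\theta$ on the quotient by $\cS_\theta$ is continuous at $\theta=0$. We conclude by taking $(U_*,H)=(U^\theta,H^\theta)$ with $\theta$ small.
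\end{proof}

\section{Stable blowup}\label{sec:blowup}

From now on, $U_*$, $H$, $\Lambda$, and $k$ are given by Proposition \ref{prop:stable}, with $\eps$ replaced by a sufficiently small number. Let $G_h$ be given by Lemma \ref{lem:potential}, and set $s=k+1$. Define $G(v)=\chi(|v|)G_h(v)$, where $\chi$ is smooth, nondecreasing, positive on $(0,\infty)$, flat at zero, and equal to one on $[1,\infty)$. Then \eqref{close} holds, and Euler's identity shows that $G$ is a defocusing potential.

We will use the following standard form of Cauchy stability.

\begin{lemma}\label{lem:cauchy}
Let $j>\frac d2$ be an integer. Let $\cD=\{t_0\leq t\leq\theta(x)\}$, where $\theta$ is bounded and $1$-Lipschitz and the base of $\cD$ is a ball or $\R^d$. Suppose that $\bar u\in C_c^\infty(\R^{1+d})$ solves the equation on $\cD$.

Data within a small distance $\epsilon$ of those of $\bar u$, in $\cH^j$ of the base, generate a solution $u$ on $\cD$. It is unique among bounded solutions of locally finite energy. The difference $u-\bar u$ is $O(\epsilon)$ in $\bigcap_{i\leq j}C^i_tH_x^{j-i}$, and is within $O(\epsilon^2)$ of the solution of the linearized equation. Replacing $G$ by a potential at a small distance $\epsilon'$ in $C^{j+2}_{\rm loc}$ adds an error $O(\epsilon')$.
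\end{lemma}

\begin{proof}
Extend the difference of the data to $\R^d$, and solve $\Box w=\nabla G(\bar u+w)-\nabla G(\bar u)$ by iteration around the linearized equation, using that $H^j$ is an algebra. Then restrict to $\cD$ by finite speed of propagation. The norms above are those of this extension. A change of potential contributes a forcing of size $O(\epsilon')$.
\end{proof}

We now choose the reference data. Let $r_0>0$ be such that $|U_*|\geq2$ for $|X|\leq10r_0$, and let $\chi_0\in C_c^\infty(B_3)$ equal one on $B_2$. For $\tau_0=\Lambda^{-n}$, prescribe at time $-2\tau_0$ the data
\[
\phi_*=\chi_0(x/r_0)\,(U_*,\pa_tU_*)(-2\tau_0,x).
\]
On $\{|x|\geq r_0\}$, these are bounded in every Sobolev space, uniformly in $\tau_0$. For small $\tau_0$, the local theory gives a smooth solution on $\{|t|\leq2\tau_0,\ |x|\geq\frac32r_0\}$. For $|x|\leq\frac74r_0$, outside the causal future of the origin, $U_*$ is a solution with the same data. The two agree on the overlap.

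Fix such a $\tau_0$ and apply \eqref{scaling} with $\lambda=\tau_0$. This leaves $U_*$ and $G_h$ unchanged and only lowers the threshold above which $G=G_h$. We may thus assume that the data are posed at $t=-2$, and that $G=G_h$ near the values of $U_*$ on $\{|X|\leq10\}$. The data $\phi_*$ have a smooth solution $\bar u$ on
\[
\cO=\{-2\leq t\leq\min(1,\tfrac14|x|-c_0)\},\qquad c_0=10^{-3},
\]
and $\bar u=U_*$ on $\cO\cap\{|X|\leq10\}$. Let $\cU$ be the ball of small radius $\eps_1$ around $\phi_*$ in $\cH^s$. By Lemma \ref{lem:cauchy}, every $\phi\in\cU$ has a solution $u$ on $\cO$.

Let $\mathfrak G$ be the group generated by translations, Lorentz transformations, and dilations. An element $\gamma$ acts by $(\gamma u)(X)=\lambda^\alpha u(\gamma^{-1}X)$, where $\lambda$ is the dilation factor of $\gamma^{-1}$. The derivative of $\gamma\mapsto\gamma U_*$ at the identity is an isomorphism $\xi\mapsto\sigma(\xi)$ from the Lie algebra onto $\cS$.

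By Proposition \ref{prop:stable} (i), $\cS$ is the range of the spectral projection $P$ of $M$ for the eigenvalues $1$ and $\Lambda$. Fix $\delta\in(0,\alpha)$ such that $M(1-P)$ has spectral radius less than $\Lambda^{-\delta}$. We also take $\delta$ outside a finite set specified in Lemma \ref{lem:green}.

\begin{proof}[Proof of Theorem \ref{main} {\rm(i)}]
{\bf Step 1} (Decaying perturbations).
The nonlinear map sending the state of $u-U_*$ at scale one to its state at scale $\Lambda^{-1}$ has the form $W\mapsto MW+Q(W)$. Here $Q(0)=0$, and $Q$ has Lipschitz constant $O(r)$ on the ball of small radius $r$. For small $V\in\ker P$, the contraction principle solves
\[
W_n=M^nV+\sum_{i<n}M^{n-1-i}(1-P)Q(W_i)-\sum_{i\geq n}(M|_\cS)^{n-1-i}PQ(W_i)
\]
with $\|W_n\|\lesssim\Lambda^{-\delta n}\|V\|$. The sequence $(W_n)_{n\geq0}$ is an orbit of the nonlinear map. Its initial point is $V+\mathsf h(V)$, where $\mathsf h(V)\in\cS$ is continuous in $V$ and is $O(\|V\|^2)$.

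\medskip\noindent
{\bf Step 2} (Modulation).
For $\gamma=\exp\xi$ near the identity, let $W(\xi)$ be the state of $\gamma u-U_*$ at scale one. Near the slice $\{t=-1,\ |x|\leq2\}$, the difference $u-U_*$ is $O(\eps_1)$ in the space-time Sobolev space $H^{k+1}$. By the trace theorem, $W(\xi)\in\cH$ is continuous in $\xi$, and
\[
W(\xi)=\sigma(\xi)+O(|\xi|^2+\eps_1).
\]
The equation $PW(\xi)=\mathsf h((1-P)W(\xi))$ is therefore a continuous fixed point problem of the form $\xi=O(|\xi|^2+\eps_1)$. Brouwer's theorem gives a solution with $|\xi|\lesssim\eps_1$. Fix the corresponding $\gamma$, and let $\tilde u=\gamma u$. By Step 1, $\tilde u$ extends to $K\cap\{t\geq-1\}$, and the state of $\tilde u-U_*$ at scale $\Lambda^{-n}$ is $O(\eps_1\Lambda^{-\delta n})$.

\medskip\noindent
{\bf Step 3} (The exterior of the cone).
For a small fixed $c'>0$, the region
\[
\cD=\{-1\leq t\leq\min(1-|x|,\tfrac34|x|-c')\}
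\]
avoids the origin and has base $B_2$. It contains the set $\{t\leq\frac12|x|,\ \frac1{4\Lambda}\leq|X|\leq\frac14\}$. Apply Lemma \ref{lem:cauchy} on $\cD$ to each rescaling $\Lambda^{-n\alpha}\tilde u(\Lambda^{-n}\cdot)$, with reference solution $U_*$. The resulting extensions agree by uniqueness. Since $k>2d+1+\frac d2$, we obtain a solution on $\Omega=\{t\leq\frac12|x|,\ 0<|X|\leq\frac14\}$ with
\begin{equation}\label{ext}
|\pa^\beta(\tilde u-U_*)(X)|\lesssim\eps_1|X|^{\delta-\alpha-|\beta|},\qquad|\beta|\leq2d+1.
\end{equation}

Let $X_*=(T,x_*)=\gamma^{-1}(0)$, so that $|X_*|\lesssim\eps_1$. Observe that
\begin{equation}\label{cover}
\cO\supset\{-2\leq t\leq c_0,\ |X|\geq10c_0\}.
\end{equation}
Hence $\cO\cup\gamma^{-1}\Omega$ contains $[-2,T)\times\R^d$. On this slab, $u$ is bounded away from $X_*$, and $|u|\sim|X-X_*|^{-\alpha}$ near $X_*$ by \eqref{ext}. An $\cH^s$ solution continues exactly as long as it stays bounded. So $u$ is the maximal $\cH^s$ solution, and it ends at time $T$. A time translation and the inverse of the initial dilation give the statement.
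\end{proof}

\begin{proof}[Proof of Theorem \ref{robust}]
We keep the normalization above and take $B=B_6$. Suppose that $u_0$ is an $\cH^s$ solution on $[-2,1]$ for the potential $G'$. Set
\[
\cR=\{|t+1|<\tfrac12,\ |x|<4\},\qquad\cR'=\{|t+1|<\tfrac34,\ |x|<5\}.
\]
Given $\eps_2>0$, Lemma \ref{lem:cauchy} shows that $\|u_0-U_*\|_{H^k(\cR)}\leq\eps_2$ if $\eps'$ is small. We show that this bound reproduces itself at a smaller scale.

By averaging, the data of $u_0-U_*$ are $O(\eps_2)$ in $\cH^k(B_4)$ at some time in $(-\frac32,-1)$. Compare with the linearized solution having these data, and split its state at scale one by $P$. For large $n$, Lemma \ref{lem:cauchy} gives, on $\cR'$,
\[
u':=\Lambda^{-n\alpha}u_0(\Lambda^{-n}\cdot)=U_*+\sigma(\xi)+w,
\]
where $\sigma(\xi)$ now denotes the symmetry mode itself, and
\[
|\xi|\leq C_n\eps_2,\qquad\|w\|_{H^k(\cR')}\leq C\Lambda^{-\delta n}\eps_2+C_n(\eps_2^2+\eps').
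\]
The constant $C$ is independent of $n$. Let $\gamma=\exp(-\xi)$ and $u_1=\gamma u'$. Since $U_*$ is smooth,
\[
\|u_1-U_*\|_{H^k(\cR)}\leq2\|w\|_{H^k(\cR')}+C_n\eps_2^2\leq\eps_2,
\]
provided that we choose $n$ large, then $\eps_2$ small, and then $\eps'$ small.

We may assume that $X\mapsto\Lambda^{-n}\gamma^{-1}X$ maps $\{|X|\leq10\}$ into $\{|X|\leq1\}$, and that $\Lambda^{n\alpha}\geq4$. Then $u_1$ is defined on $\{|X|\leq10\}$. Where it is close to $U_*$, it solves the equation for the homogeneous part of $G'$. We can therefore iterate with the same constants, obtaining $u_j$ with $|u_j(-1,0)|\gtrsim1$ for all $j$. Undoing the transformations gives points in $\{|X|\leq1\}$ at which $|u_0|\gtrsim2^j$. This contradicts the boundedness of $u_0$.
\end{proof}

\section{Non-uniqueness past the singularity}\label{sec:forward}

We continue the solution $\tilde u$ of Section \ref{sec:blowup} into
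\[
K_+=\{0<t\leq t_1,\ |x|\leq3t\},\qquad t_1=\tfrac1{16}.
\]
The perturbation need not be smooth across the forward light cone. We therefore use energy estimates together with the vector fields
\[
Z\in\{x_i\pa_j-x_j\pa_i,\ \ x_i\pa_t+t\pa_i,\ \ t\pa_t+x\cdot\nabla\}.
\]
Let $\nu=\frac d2-1-\alpha$, which is positive by supercriticality. For functions on $(0,t_1]\times\R^d$ supported in $K_+$, define
\begin{align*}
\|v\|_{\cV_j}&=\sup_{0<t\leq t_1}t^{-\nu-\delta}\sum_{|\beta|\leq j}\|\pa Z^\beta v(t)\|_{L^2},\\
\|f\|_{\cF_j}&=\sup_{0<t\leq t_1}t^{1-\nu-\delta}\sum_{|\beta|\leq j}\|Z^\beta f(t)\|_{L^2}.
\end{align*}
On $K_+$, we have $|Zv|\lesssim t|\pa v|$. Together with Poincar\'e's inequality, this gives
\begin{equation}\label{L2}
\|Z^\beta v(t)\|_{L^2}\lesssim t^{1+\nu+\delta}\|v\|_{\cV_j},\qquad|\beta|\leq j+1.
\end{equation}
We also have
\begin{equation}\label{Linf}
|Z^\beta v(t,x)|\lesssim t^{\delta-\alpha}\|v\|_{\cV_{2d}},\qquad|\beta|\leq d.
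\end{equation}
To see this, rescale to $t=1$. Away from $|x|=1$, the fields $Z$ span all derivatives, and Sobolev's inequality applies. Near $|x|=1$, use Sobolev's inequality on spheres and then in the radial variable.

\begin{lemma}\label{lem:green}
For all $\delta\in(0,\alpha)$ outside a finite set, there is a bounded linear operator $\mathcal G:\cF_{2d}\to\cV_{2d}$ such that $(\Box-H)\mathcal Gf=f$.
\end{lemma}

\begin{proof}
Solutions supported in $|x|\leq3t$ keep this property as $t$ increases. Their rescaled states
\[
\big(t^\alpha v(t,t\,\cdot),\ t^{\alpha+1}(\pa_tv)(t,t\,\cdot)\big)\in H^1_0(B_3)\times L^2(B_3)
\]
have norm $t^{-\nu}\|\pa v(t)\|_{L^2}$. Let $M_+$ be the evolution of these states from $\Lambda^{-1}t_1$ to $t_1$ under $\Box v=Hv$. The free evolution has norm $\Lambda^{-\nu}<1$. The Duhamel term gains a derivative and is compact. Hence $M_+$ has only finitely many spectral points of modulus at least one.

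Assume that none has modulus $\Lambda^\delta$, and let $P_+$ be the spectral projection for those of larger modulus. For $f\in\cF_0$, the states at the times $\Lambda^nt_1$, $n\leq0$, must satisfy $Y_{n+1}=M_+Y_n+f_n$, where $\|f_n\|\lesssim\Lambda^{\delta n}\|f\|_{\cF_0}$. A solution with $\|Y_n\|\lesssim\Lambda^{\delta n}\|f\|_{\cF_0}$ is
\[
Y_n=\sum_{i<n}M_+^{n-1-i}(1-P_+)f_i-\sum_{n\leq i<0}M_+^{n-1-i}P_+f_i,
\]
where negative powers act on the range of $P_+$. This defines $\mathcal G:\cF_0\to\cV_0$.

Now let $f\in\cF_{2d}$ and $v=\mathcal Gf$. Suppose that $v\in\cV_{j-1}$, with $1\leq j\leq2d$. By \eqref{L2} and $|Z^\beta H|\lesssim t^{-2}$, we have $f':=f+Hv\in\cF_j$. Extend $v$ and $f'$ by zero to $t\leq0$. Since $\|\pa v(t)\|_{L^2}\to0$ as $t\to0$, the equation $\Box v=f'$ holds on $\{t<t_1\}$.

The distributions $Z^\beta f'$, $|\beta|\leq j$, have no additional term at the origin. Indeed, the corresponding functions are integrable, and $Z[\chi(X/\epsilon)]$ is bounded uniformly in $\epsilon$ for a cutoff $\chi$. The commutator $[\Box,Z]$ is $0$ or $2\Box$. So $Z^\beta v$ is the forward solution of a free wave equation whose source is a combination of the $Z^{\beta'}f'$, $|\beta'|\leq j$. The energy inequality gives
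\[
\|\pa Z^\beta v(t)\|_{L^2}\lesssim\|f'\|_{\cF_j}\int_0^t\tau^{\nu+\delta-1}d\tau.
\]
Thus $v\in\cV_j$, and induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm(ii)}]
{\bf Step 1} (A growing mode).
Let
\[
\zeta=(t^2-|x|^2)_+^d\;t^{-b_*}\,\mathbf e.
\]
With $\sigma=t^2-|x|^2$, we have $\Box\sigma^d=-4db_*\sigma^{d-1}$ and $2\pa^\mu\sigma^d\,\pa_\mu t^{-b_*}=4db_*\sigma^{d-1}t^{-b_*}$. Hence
\[
\Box\zeta=-b_*(b_*+1)t^{-2}\zeta=H\zeta
\]
by Proposition \ref{prop:stable} (ii). Each $Z^\beta\zeta$ is $\sigma_+^d$ times a smooth function, and is homogeneous of degree $\frac{d+1}2>\delta-\alpha$. Therefore $\zeta\in\cV_{2d}$.

\medskip\noindent
{\bf Step 2} (The continuations).
Let $w_e=\tilde u-U_*$ on $\Omega$, and set
\[
\cN(w)=\nabla G(U_*+w)-\nabla G(U_*)-Hw.
\]
Let $\chi=\chi(|x|/t)$ vanish for $|x|\leq2t$ and equal one for $|x|\geq\frac52t$. We seek a solution $U_*+\chi w_e+v$ with $v$ supported in $K_+$. The equation for $v$ is
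\[
(\Box-H)v=\cN_1(v):=\cN(\chi w_e+v)-\chi\cN(w_e)-[\Box,\chi]w_e.
\]
The right-hand side is supported in $K_+$.

By \eqref{ext}, $\|\cN_1(0)\|_{\cF_{2d}}\lesssim\eps_1$. For small $v,v'\in\cV_{2d}$, we claim that
\[
\|\cN_1(v)-\cN_1(v')\|_{\cF_{2d}}\lesssim\big(\eps_1+\|v\|_{\cV_{2d}}+\|v'\|_{\cV_{2d}}\big)\|v-v'\|_{\cV_{2d}}.
\]
Indeed, \eqref{ext} and \eqref{Linf} keep the arguments of $G$ comparable in size to $t^{-\alpha}$. There the $j$th derivatives of $G$ are $O(t^{-\alpha(p+1-j)})$, and $|Z^\beta U_*|\lesssim t^{-\alpha}$. The function $\cN$ vanishes to second order at zero. After applying at most $2d$ vector fields, each term has at most one factor carrying more than $d$ of them. We bound that factor in $L^2$ and the others in $L^\infty$, by \eqref{ext}, \eqref{L2}, and \eqref{Linf}. This proves the claim.

If $\eps_1$ and $|a|$ are small, the contraction principle gives a small solution $v^a\in\cV_{2d}$ of
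\[
v^a=a\zeta+\mathcal G\cN_1(v^a).
\]
The equation determines $a$ from $v^a$, so the $v^a$ are distinct. They differ arbitrarily close to $t=0$, since bounded solutions that agree up to a positive time agree afterwards.

\medskip\noindent
{\bf Step 3} (Gluing and conservation of energy).
We now have solutions $\tilde u^a$ on $\{0<|X|\leq t_1\}$. They satisfy $|\tilde u^a|\sim|X|^{-\alpha}$ and equal $\tilde u$ for $t<\frac13|x|$. For small $\eps_1$, the set $\gamma(\cO\cap\{|X|\leq1\})$ lies in $\{t<\frac13|x|\}$. So $\gamma^{-1}\tilde u^a$ agrees with $u$ on its overlap with $\cO$. By \eqref{cover}, we obtain distinct solutions $u^a$ on $[-2,c_0]\times\R^d$ minus the point $X_*$, where $T<c_0$. They equal $u$ for $t<T$ and are bounded away from $X_*$.

Near $X_*$, we have $|u^a|^p\lesssim|X-X_*|^{-\alpha-2}$. Consequently,
\[
\big\||u^a(t)|^p\big\|_{L^2_x}\lesssim1+|t-T|^{\nu/2-1},
\]
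which is integrable because $\nu>0$. Thus $u^a\in L^p_tL^{2p}_x$ and $\nabla G(u^a)\in L^1_tL^2_x$. Cutting out a ball of radius $\epsilon$ around $X_*$ produces an error $O(\epsilon^{d-1-\alpha})$ in the weak formulation. Hence the equation holds across $X_*$, and Duhamel's formula gives $(u^a,\pa_tu^a)\in C_t\cH^1$.

The energy is constant on each side of $T$, because $u^a$ is bounded on compact time intervals there and the forcing lies in $L^1_tL^2_x$. Its quadratic part is continuous at $T$. Its potential part is continuous at $T$ by dominated convergence, since $G(u^a)\lesssim|x-x_*|^{-2\alpha-2}$ near $X_*$ and $2\alpha+2<d$. So the energy is conserved.
\end{proof}

\section{Random initial data}\label{sec:random}

We decrease the radius of $\cU$, if necessary, so that it is less than the constant $\eps'$ of Theorem \ref{robust}.

\begin{proof}[Proof of Theorem \ref{random}]
(i) Let $\phi\in\cU$, and split the series \eqref{rand} at $|n|=N$. As $N\to\infty$, the partial sum with all coefficients equal to one converges to $\phi$ in $\cH^s$, and the random tail tends to zero in mean square. Fix $N$ large. With probability at least $\frac12$, the tail is small. Independently, and with positive probability, the finitely many remaining coefficients are all close to one. On the intersection of these events, $\phi^\omega\in\cU$, and Theorem \ref{main} applies.

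(ii) The randomization acts on $\phi_j$ as the Fourier multiplier with smooth symbol
\[
\mu_j^\omega(\xi)=\sum_ng_{n,j}(\omega)\psi(\xi-n).
\]
For each $\xi$, its real part is a nondegenerate Gaussian variable. By Fubini's theorem, almost surely both symbols are nonzero on a symmetric open set of full measure.

Let $\mathcal C$ be the space of real pairs with Fourier transforms in $C_c^\infty$. Dividing by the symbols shows that $\{\phi^\omega:\phi\in\mathcal C\}$ is almost surely dense in $\cH^s$. Choose a sequence $\phi^i\in\mathcal C$ that is dense, for each integer $R$, among the elements with frequency support in $B_R$. Then almost surely $(\phi^i)^\omega\in\cU$ for some $i$. Hence, for some $I$, the event
\[
\mathcal A=\{(\phi^i)^\omega\in\cU\text{ for some }i\leq I\}
\]
has probability greater than $\theta$.

For a fixed unit vector $x_0$ and large $\ell$, set $\phi=\sum_{i\leq I}\phi^i(\cdot-i\ell x_0)$. Randomization commutes with translations, and each $(\phi^i)^\omega$ is a Schwartz pair. So, for every $\omega\in\mathcal A$ and all sufficiently large $\ell$, a translate of $\phi^\omega$ is within $\eps'$ of $\phi_*$ in $\cH^s(B)$. Theorem \ref{robust} then gives blowup. By Fatou's lemma, the probability of blowup exceeds $\theta$ for large $\ell$.
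\end{proof}

\end{document}
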